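\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\best}{best}
\DeclareMathOperator{\own}{own}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}

\title{Tight Bounds for Staircase Matrix Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The SMAWK algorithm finds the row minima of a totally monotone matrix in linear time. In many applications only a staircase-shaped part of the matrix is defined, and in dynamic programming its columns also arrive online. Klawe and Kleitman solved this problem in $O(n\alpha(n))$ time in 1990, and whether the inverse-Ackermann factor is necessary has remained open. Chan removed it using randomization, for matrices that satisfy the stronger Monge condition.

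We give a deterministic $O(n)$-time algorithm for all totally monotone staircase matrices. It also works online. Hence one-dimensional dynamic programming with concave costs takes linear time, and two sequences of lengths $m$ and $n$ can be aligned under concave gap costs in $O(mn)$ time.

The proof counts witness lists, loosely resembling a count that van der Hoog, Rotenberg, and Rutschmann use to obtain adaptive lower bounds for convex hulls. We use our count for an upper bound. Each node of a tournament over the columns elects one witness row. We show that a level of the tournament can be run at a cost that is logarithmic in its number of witness lists, plus a constant per node, and that this number grows slowly from each level to the next.
\end{abstract}

\section{Introduction}

In \emph{matrix searching}, the entries of a matrix are evaluated on demand, and we want the minimum of every row. The matrix is \emph{totally monotone} if, going down the rows, any two columns exchange their order at most once, and always in the same direction. Three versions of the problem are classical:
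\begin{itemize}[noitemsep]
\item full matrices, where the SMAWK algorithm takes linear time~\cite{smawk};
\item triangular matrices in which a later column, once ahead of an earlier one, stays ahead. These take linear time, also online~\cite{wilber,galilpark,larsch};
\item triangular matrices in which an \emph{earlier} column, once ahead of a later one, stays ahead.
\end{itemize}
This paper is about the third version. There, a new column may take the lead briefly and then return it, so the row minima do not move in one direction. Such matrices arise in distance and visibility problems for convex polygons~\cite{aggarwalklawe} and in sequence alignment with concave gap costs~\cite{millermyers,galilgiancarlo}.

\subparagraph{The inverse-Ackermann barrier.}
A stack and binary search solve the problem in $O(n\log n)$ time~\cite{millermyers,galilgiancarlo}. Aggarwal and Klawe~\cite{aggarwalklawe} obtained $O(n\log\log n)$ time. Klawe and Kleitman~\cite{kk} improved this to $O(n\alpha(n))$, also for the online problem. Larmore~\cite{larmore} gave an algorithm that matches the decision-tree complexity of the problem, but that complexity was not determined. There was some reason to expect it to be superlinear: Klawe~\cite{klawe} proved an $\Omega(n\alpha(n))$ lower bound for more general shapes of partial matrices.

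The closest later result that we know of is by Chan~\cite{chan}. He finds the row minima of a \emph{Monge} staircase matrix in $O(n)$ \emph{expected} time. To our knowledge, $O(n\alpha(n))$ has remained the best bound for totally monotone staircase matrices even with randomization, and the best deterministic bound even for Monge ones.

\subparagraph{Counting witnesses.}
Van der Hoog, Rotenberg, and Rutschmann~\cite{hrr1,hrr2} analyze convex hull algorithms as follows. They fix a \emph{universe} of inputs, and ask each discarded point to name a \emph{witness} for why it was discarded. They then count witness lists, using an injective encoding in which every element makes one restricted choice. The logarithm of the count gives a lower bound, and they show that a recursion which splits at medians meets it.

Our accounting is loosely similar, but concerns the internal queries of an algorithm. The universe is the set of query sequences that one level of a tournament can receive. The witness of a node is the last query that made it do any work. Splitting the possible witness lists at a median then gives an algorithm. Searching over a small set of possibilities in this way goes back to Fredman~\cite{fredman}, and has been developed further by Chan and Zheng~\cite{chanzheng}. Our weights follow the weighted majority algorithm~\cite{lw}.

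\subparagraph{Contribution.}
We show that the third version takes deterministic linear time, online and offline.

Build a balanced tournament over the columns. Each node has a single \emph{threshold} row, from which on its left child beats its right child. Finding all thresholds is too expensive, so a node looks for its threshold only as far as the queries from above require. Each step of this search sends new queries to both children. If the number of queries doubles on every level, then we make $\Omega(n\log n)$ comparisons.

We charge a level for the logarithm of the number of \emph{possible} query sequences, rather than for the length of the sequence it receives. That alone is not enough, since every comparison could add one bit to this logarithm on the next level. The main observation is that it does not: the witness of a node determines the outcomes of all but the last of its comparisons. As a result, the cost grows by a factor of at most $3/2$ per level, while the number of nodes doubles.

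\section{Model, Witnesses and Theorems}
\label{sec:results}

\subparagraph{Model of computation.}
We work on a RAM, and access the matrix only by comparing two entries of the same row, at unit cost. Ties are broken by column index, so every row has a strict order. Column $a$ \emph{beats} column $b$ in row $t$ if it is smaller in this order. For a set $A$ of columns defined in row $t$, we write $\best(A,t)$ for the one that beats all others. Logarithms are in base two.

\begin{definition}
In a \emph{staircase matrix}, after possibly reversing the order of the rows and of the columns, row $t$ is defined in columns $1,\ldots,\ell_t$, where $\ell_1\le\ell_2\le\cdots$. It is \emph{totally monotone} if one of the following two conditions holds for all $t<t'$ and $a<b\le\ell_t$:
\begin{align}
&\text{if $a$ beats $b$ in row $t$, then $a$ beats $b$ in row $t'$;}\tag{M}\\
&\text{if $b$ beats $a$ in row $t$, then $b$ beats $a$ in row $t'$.}\tag{M$'$}
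\end{align}
A \emph{triangle} of size $n$ has $n$ rows, has $\ell_t=t$, and satisfies (M). An algorithm for triangles is \emph{online} if it accesses column $t$ only after it has reported the minimum of row $t-1$. It may then access that column in every row $t'\ge t$.
\end{definition}

We use one published result. SMAWK~\cite{smawk} finds the row minima of a fully defined totally monotone matrix with $x$ rows and $y$ columns in $O(x+y)$ time. We also use the following consequence of (M).

\begin{lemma}\label{lem:monotone}
Assume (M). Let $A$ and $B$ be sets of columns defined in row $t$, with all of $A$ before all of $B$. If $\best(A\cup B,t)\in A$, then $\best(A\cup B,t')\in A$ for all $t'\ge t$. In particular, the best column of a fixed set never moves to the right.
\end{lemma}
\begin{proof}
The column $\best(A\cup B,t)$ beats every column of $B$ in row $t$. By (M), it also does so in row $t'$.
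\end{proof}

\subsection{Our results}

\begin{theorem}\label{thm:comparisons}
Let $n$ be a power of two. There is a deterministic online algorithm that finds the row minima of any triangle of size $n$ with at most $929n$ comparisons.
\end{theorem}

\begin{theorem}\label{thm:time}
(i) The row minima of a triangle of size $n$ can be found online in deterministic $O(n)$ time. (ii) The row minima of a totally monotone staircase matrix with $m$ rows and $n$ columns can be found in deterministic $O(m+n)$ time.
\end{theorem}

\subparagraph{Implications.}
Both bounds of Theorem~\ref{thm:time} are optimal. They remove the inverse-Ackermann factor from any use of the Klawe--Kleitman routine, and Section~\ref{sec:dp} spells this out for dynamic programming. Our algorithm has large constants and uses a precomputed table, so we make no claim that it is practical.

\subsection{Searching for many thresholds}
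\label{sec:search}

We first solve an abstract problem that contains no matrix. There are $N$ \emph{items}. Item $u$ has a finite interval of \emph{admissible} rows and a hidden integer threshold $\tau_u$. A \emph{query} $(u,t)$, with $t$ admissible, asks whether $t\ge\tau_u$. We receive a \emph{stream} of queries, and must answer each before seeing the next. To learn about the thresholds we make \emph{probes}: the probe $(u,z)$ reveals whether $z\ge\tau_u$. We know in advance a finite \emph{universe} $\cU$ of streams that contains the actual one. Every stream in $\cU$ has length at most $Q$.

\begin{definition}
A \emph{witness list} of a stream is a vector $y=(y_1,\ldots,y_N)$, where each $y_u$ is either $\bot$ or the row of some query to $u$ in that stream. We write $\cY$ for the set of all witness lists of all streams in $\cU$.
\end{definition}

\begin{lemma}\label{lem:vectors}
At most $2^{X/100+8N}$ vectors of $N$ non-negative integers have sum at most $X$. Consequently, a stream in $\cU$ has at most $2^{Q/100+8N}$ witness lists.
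\end{lemma}
\begin{proof}
Put $\xi=2^{-1/100}$, so that $1/(1-\xi)<2^8$. Summing over all non-negative integer vectors $v$, the count is at most $\sum_v\xi^{\,v_1+\cdots+v_N-X}=\xi^{-X}(1-\xi)^{-N}$. A witness list is described by giving, for each $u$, the position of the chosen query among the queries to $u$, or $0$ for $\bot$. These numbers sum to at most $Q$.
\end{proof}

Algorithm~\ref{alg:answer} maintains, for each item $u$, the interval $I_u$ of admissible rows whose answer does not yet follow from the probes. It also maintains a set $\cA$ of witness lists, initially $\cY$. The \emph{weight} of a list $y$ is $2^k$, where $k$ is the current number of items $u$ with $y_u\in I_u$.

\begin{algorithm}[h]
\caption{Answer$(u,t)$.}\label{alg:answer}
\begin{algorithmic}[1]
\WHILE{$t\in I_u$}
\STATE remove from $\cA$ every list $y$ with $y_u\notin I_u$\label{line:remove}
\STATE $z\gets$ the smallest weighted median of the rows $y_u$, over $y\in\cA$
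\STATE probe $(u,z)$
\STATE if $z\ge\tau_u$, remove the rows $\ge z$ from $I_u$; otherwise remove the rows $\le z$
\ENDWHILE
\STATE \textbf{return} the answer to $(u,t)$, which now follows from the probes
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:search}
Put $P=3(\log|\cU|+Q/100+9N)$.
\begin{enumerate}[(i),noitemsep]
\item Algorithm~\ref{alg:answer} answers any stream in $\cU$ with at most $P$ probes.
\item Fix a stream in $\cU$ and let the thresholds vary. Then the sequence of probe outcomes takes at most $2^{(Q+P)/100+17N}$ different values.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the execution up to any moment. Let $y^*_u$ be the row of the last query to $u$ that has entered the loop so far, or $\bot$ if there is none. Then $y^*$ is a witness list of the stream, so $y^*\in\cY$. Since $I_u$ only shrinks, we have:
\begin{equation}\label{eq:witness}
y^*_u\in I_u\quad\text{at the start of every iteration for $u$ up to this moment.}
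\end{equation}

(i) By~\eqref{eq:witness}, line~\ref{line:remove} has never removed $y^*$. Thus $\cA$ is never empty, and its total weight is always at least $1$. After line~\ref{line:remove}, every $y\in\cA$ has $y_u\in I_u$. The lists with $y_u\le z$ carry at least half of the weight, and so do those with $y_u\ge z$. The probe halves the weight of every list in one of these two groups. So each probe multiplies the total weight by at most $3/4$. The initial weight is at most $|\cY|2^N$, and $\log|\cY|\le\log|\cU|+Q/100+8N$ by Lemma~\ref{lem:vectors}. As $\log(4/3)>1/3$, there are at most $3(\log|\cY|+N)\le P$ probes.

(ii) Take $y^*$ at the end of the execution. We encode the outcomes by three vectors: the list $y^*$, the number of probes made for each item, and the outcome of the last probe of each item.

To decode, we replay the algorithm on the fixed stream. Suppose it makes a probe $(u,z)$. The second vector tells us whether this is the last probe of $u$. If so, the third vector gives its outcome. If not, then~\eqref{eq:witness} says that $y^*_u$ is still in $I_u$ after the probe. Hence $z\ne y_u^*$, and $z\ge\tau_u$ holds exactly when $z>y^*_u$.

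The encoding is therefore injective. By Lemma~\ref{lem:vectors}, the three vectors take at most $2^{Q/100+8N}$, $2^{P/100+8N}$ and $2^N$ values.
\end{proof}

Part (ii) is what lets us apply the lemma on many levels in a row. The trivial bound on the number of outcome sequences is $2^P$, which would be too weak.

\section{A Linear Number of Comparisons}
\label{sec:comparisons}

Fix a triangle of size $n=2^J$. A \emph{block} of level $j$, for $0\le j\le J$, is an interval $\{(p-1)2^j+1,\ldots,p2^j\}\subseteq\{1,\ldots,n\}$. We use blocks both as sets of rows and as sets of columns. There are $N_j=n/2^j$ blocks of level $j$. A block $u$ of positive level has a left child $u_L$ and a right child $u_R$. In this section we count only comparisons.

\subsection{Champions and duels}

We regard each block $u$ of positive level as an item. Its admissible rows are $\max u,\ldots,n$. Its threshold $\tau_u$ is the first admissible row $t$ with $\best(u,t)\in u_L$, or $n+1$ if there is none. By Lemma~\ref{lem:monotone}, we have $\best(u,t)\in u_L$ exactly when $t\ge\tau_u$.

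Every level $j\ge1$ runs its own copy of Algorithm~\ref{alg:answer}, whose items are the $N_j$ blocks of that level. We call it the \emph{search} of level $j$, and specify its universe in Section~\ref{sec:counting}. The searches are connected by two procedures:
\begin{itemize}
\item $\operatorname{Champion}(u,t)$ returns $\best(u,t)$. If $u$ has level $0$, it returns the only column of $u$. Otherwise it gives the query $(u,t)$ to the search of the level of $u$. It then returns $\operatorname{Champion}(u_L,t)$ if $t\ge\tau_u$, and $\operatorname{Champion}(u_R,t)$ if not.
\item $\operatorname{Duel}(u,v,t)$, for two blocks of the same level, compares $\operatorname{Champion}(u,t)$ with $\operatorname{Champion}(v,t)$ in row $t$. Its \emph{outcome} is one bit, saying which block won. The \emph{level} of the duel is that of $u$ and $v$.
\end{itemize}
A probe $(u,z)$ is carried out as $\operatorname{Duel}(u_L,u_R,z)$. So the probes of the search of level $j$ are duels of level $j-1$. Both procedures are correct by induction on the level, and they access only columns of the blocks they are given. Every duel makes exactly one comparison of its own.

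\subsection{Reducing row minima to duels}

Let $t$ be a row, and let $\beta$ be the block of level $j$ that contains it. If $\beta$ is not the first block of its level, the \emph{owner} $\own_j(t)$ is the block of level $j$ that contains $\best(\{1,\ldots,\min\beta-1\},t)$. Thus $\own_0(t)$ is the best of the columns $1,\ldots,t-1$ in row $t$. A row $t$ is a \emph{break} of level $j$ if $t-1$ and $t$ lie in the same block of level $j$ and have different owners on that level.

We process the rows in increasing order. At row $t$, we go through the non-first blocks $\beta$ with $\min\beta=t$, from the highest level to the lowest, and compute the owners of all rows of $\beta$. Let $\beta$ have level $j$ and parent $\pi$. If $\pi$ is the first block of its level, then the sibling of $\beta$ owns all rows of $\beta$. Otherwise let $A$ be the set of columns before $\pi$, and do the following.
\begin{enumerate}[(1)]
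\item Cut $\beta$ into pieces at the breaks of level $j+1$. All rows of a piece have the same owner $\gamma$ on level $j+1$. Locate $\tau_\gamma$ relative to the piece by binary search, using duels between $\gamma_L$ and $\gamma_R$. For each $s\in\beta$, this gives the block $g(s)$ of level $j$ that contains $\best(A,s)$.
\item If $\beta$ is a left child, then $\own_j(s)=g(s)$. Otherwise let $\sigma$ be its sibling. By Lemma~\ref{lem:monotone}, the rows $s\in\beta$ with $\best(A\cup\sigma,s)\in A$ form a suffix of $\beta$. Find this suffix by binary search, using $\operatorname{Duel}(g(s),\sigma,s)$. The owner is $g(s)$ on the suffix, and $\sigma$ before it.
\end{enumerate}
We call the duels requested in these two steps \emph{owner duels}. Finally, we compare $\own_0(t)$ with column $t$ in row $t$ and report the winner. For $t=1$ we report column $1$. The duels made at row $t$ involve only columns before $t$, so the algorithm is online.

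\begin{lemma}\label{lem:owners}
There are at most $3(j+1)N_j$ owner duels of level $j$.
\end{lemma}
\begin{proof}
Let $B_j$ be the number of breaks of level $j$, so $B_J=0$. A break of level $j$ is a break of level $j+1$, or the threshold of a block of level $j+1$, or the first row of a suffix found in step (2). There are at most $N_{j+1}$ rows of each of the last two kinds. Hence $B_j\le B_{j+1}+2N_{j+1}$, and so $B_j\le2N_j$.

Step (1) therefore handles at most $N_j+B_{j+1}\le2N_j$ pieces on level $j$, and step (2) makes at most $N_j/2$ binary searches. Each binary search is over at most $2^j$ rows, and takes at most $j+1$ duels.
\end{proof}

\subsection{The counting argument}
\label{sec:counting}

\begin{definition}
The \emph{record} of level $j$ is the sequence of outcomes of all duels of level at least $j$, in the order in which they finish. Let $\cR_j$ be the set of these records over all triangles of size $n$. Put $H_j=\log|\cR_j|$, and let $D_j$ be the maximum length of a record in $\cR_j$.
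\end{definition}

\begin{lemma}\label{lem:record}
Let $j\ge1$, and suppose that the searches of all levels above $j$ have been fixed. Then the record of level $j$ depends only on the triangle. It determines the stream received by the search of level $j$, and this stream is twice as long as the record.
\end{lemma}
\begin{proof}
A duel of level at least $j$ is either an owner duel of such a level or a probe of a search above level $j$. The column returned by Champion is used only in the comparison of the duel that asked for it. So the owner computations of levels at least $j$, and the searches above level $j$, depend on the triangle only through the outcomes of these duels. We can therefore run this part of the algorithm by itself, writing down its calls to Champion on level $j$ without executing them. We may take the duel outcomes from the triangle, which gives the first claim, or from the record, which gives the second.

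Each duel of level at least $j$ starts two descents, and each descent passes level $j$ once. There are no other queries on level $j$.
\end{proof}

We can now fix the universes, for $j=J,J-1,\ldots,1$ in this order. The universe $\cU_j$ of the search of level $j$ consists of the streams determined by the records in $\cR_j$. By Lemma~\ref{lem:record}, this refers only to searches that have already been fixed. Moreover, $\cU_j$ contains the stream produced by any triangle, $\log|\cU_j|\le H_j$, and all its streams have length at most $2D_j$.

\begin{lemma}\label{lem:growth}
Put $\Phi_j=D_j+10H_j$. For $1\le j\le J$,
\[
\Phi_{j-1}\le\tfrac32\,\Phi_j+(200+66j)\,N_j.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:search} with $N=N_j$ and $Q=2D_j$. The number $P$ in that lemma satisfies
\[
P\le3H_j+0.06\,D_j+27N_j.
\]
By Lemma~\ref{lem:owners}, there are at most $6jN_j$ owner duels of level $j-1$. Every other duel of level $j-1$ is a probe of the search of level $j$. So Lemma~\ref{lem:search}(i) gives
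\begin{equation}\label{eq:D}
D_{j-1}\le D_j+P+6jN_j\le1.06\,D_j+3H_j+(27+6j)N_j.
\end{equation}

Next we count records. The record of level $j-1$ can be recovered from three sequences: the record of level $j$, the outcomes of the probes of the search of level $j$, and the outcomes of the owner duels of level $j-1$. Indeed, run the algorithm as in the proof of Lemma~\ref{lem:record}, one level further down, and read each outcome from the appropriate sequence.

The first sequence takes $2^{H_j}$ values. It fixes the stream of level $j$, so Lemma~\ref{lem:search}(ii) bounds the number of values of the second. The third can be padded to exactly $6jN_j$ bits. Therefore
\begin{equation}\label{eq:H}
H_{j-1}\le H_j+\frac{2D_j+P}{100}+(17+6j)N_j\le1.03\,H_j+0.0206\,D_j+(17.27+6j)N_j.
\end{equation}
Adding ten times~\eqref{eq:H} to~\eqref{eq:D} yields $\Phi_{j-1}\le1.266\,D_j+13.3\,H_j+(199.7+66j)N_j$, which implies the lemma.
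\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparisons}]
There are no duels of level $J$, so $\Phi_J=0$. Lemma~\ref{lem:growth} gives
\[
D_0\le\Phi_0\le\sum_{j\ge1}\Big(\frac32\Big)^{j-1}(200+66j)\frac{n}{2^j}
=\frac{2n}{3}\,(200\cdot3+66\cdot12)=928n.
\]
The algorithm makes one comparison per duel, and at most one more per row.
\end{proof}

\section{Linear Running Time}
\label{sec:time}

Algorithm~\ref{alg:answer} handles exponentially many witness lists, so we run it only on tiny triangles, and only in a preprocessing step. Combining a block decomposition with precomputed decision trees is a known technique; see Larmore~\cite{larmore} and Pettie and Ramachandran~\cite{pr}. The decomposition below is in the spirit of~\cite{aggarwalklawe,kk}. We give the details to show that it works online.

\subsection{Reducing to small triangles}

A \emph{step} of a staircase matrix is a maximal set of rows of the same positive length.

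\begin{lemma}\label{lem:steps}
Consider a staircase matrix with $m$ rows and $n$ columns that satisfies (M). Given the minimum of the last row of every step, all row minima can be found in $O(m+n)$ time. The steps are handled in order, and each needs only the columns defined in it and the minimum of its own last row.
\end{lemma}
\begin{proof}
We keep a stack of columns in increasing order. For each step, push the columns that are defined for the first time in this step. Let $v$ be the minimum of its last row. Run SMAWK on the rows of the step and the columns from $v$ to the top of the stack. Then pop all columns above $v$.

A popped column loses to an earlier column, so by (M) it is not the minimum of any later row. Hence the stack contains all minima of the current step, including $v$. A column before $v$ loses to $v$ in the last row of the step, so by (M) it loses to $v$ throughout the step. This proves correctness. Every column given to SMAWK, except $v$, is popped afterwards, so the total time is $O(m+n)$.
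\end{proof}

\begin{lemma}\label{lem:reduce}
Let $n\ge2$ be a power of two, and let $b$ be the smallest power of two with $b\ge\log n$. The online problem on a triangle of size $n$ reduces, in $O(n)$ time, to $n/b$ online problems on triangles of size $b$.
\end{lemma}
\begin{proof}
Cut $\{1,\ldots,n\}$ into $r=n/b$ blocks $\beta_1,\ldots,\beta_r$ of size $b$, and let $e_p=\max\beta_p$. The small triangles are the diagonal ones, with rows and columns in $\beta_p$. It remains to find, before we process $\beta_p$, the best column of $\beta_1\cup\cdots\cup\beta_{p-1}$ in each row of $\beta_p$. These rows and columns form a staircase matrix with steps $\beta_2,\ldots,\beta_r$. By Lemma~\ref{lem:steps}, it suffices to find
\[
v_p=\best(\beta_1\cup\cdots\cup\beta_{p-1},\,e_p)
\]
by the time we reach $\beta_p$.

We keep a list $L_\Delta$ of columns for every dyadic interval $\Delta\subseteq\{1,\ldots,r\}$. After finishing $\beta_q$, partition $\{q+1,\ldots,r\}$ into dyadic intervals $\Delta_1<\cdots<\Delta_k$, with $k\le\log r\le b$. Use SMAWK to compute all columns $c_i=\best(\beta_q,e_{\max\Delta_i})$ in $O(b)$ time, and put $c_0=\max\beta_q$. By Lemma~\ref{lem:monotone}, for every $p\in\Delta_i$ the column $\best(\beta_q,e_p)$ lies in $\{c_i,\ldots,c_{i-1}\}$. Append these columns to $L_{\Delta_i}$. Over all $i$, this appends at most $b+k$ columns.

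When we reach $\beta_{\min\Delta}$, the list $L_\Delta$ is complete and sorted, and its columns are defined in all rows $e_p$ with $p\in\Delta$. If it is not empty, we run SMAWK on these rows and columns. Then $v_p$ is the best of the $O(\log r)$ results for the intervals that contain $p$.

The lists have total length $O(n)$, and the dyadic intervals have total length $O(r\log r)=O(n)$. So the reduction takes $O(n)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time} (i)]
We may assume that $n$ is a large power of two. To pad a triangle, repeat its last row and add columns that lose to all earlier columns. Applying Lemma~\ref{lem:reduce} twice leaves $n/b$ online problems of a common size $b=O(\log\log n)$.

Up to the order within each row, there are at most $(b!)^b$ triangles of size $b$. We enumerate them, and compute the universes of Section~\ref{sec:counting} level by level, by simulation. We then run the algorithm of Theorem~\ref{thm:comparisons} on every triangle, and merge the resulting sequences of comparisons and reports into a decision tree. All of this takes $2^{b^{O(1)}}=o(n)$ time. Every path in the tree has $O(b)$ nodes and obeys the online restriction. Following the tree thus solves each small problem in $O(b)$ time.
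\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time} (ii)]
If the matrix satisfies (M$'$), fill the undefined entries with $+\infty$, breaking ties among them in favor of the earlier column. The full matrix still satisfies (M$'$), so SMAWK applies.

Suppose that it satisfies (M), and discard the columns that are never defined. Form a triangle whose row $\ell$ is the last row of the first step of length at least $\ell$, cut off after $\ell$ columns. These rows appear in their original order, possibly with repetitions, so (M) holds. The row minima of this triangle include the minimum of the last row of every step. Part (i) and Lemma~\ref{lem:steps} finish the proof.
\end{proof}

\subsection{Dynamic programming with concave costs}
\label{sec:dp}

\begin{corollary}\label{cor:dp}
Let $w$ be computable in constant time, and suppose that
\[
w(a,t')-w(b,t')\le w(a,t)-w(b,t)\qquad\text{for all }a<b<t<t'.
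\]
Let $g(0)$ be given, and let $g(t)$ be computable from $f(t)$ in constant time. Then the values
\[
f(t)=\min_{0\le a<t}\big(g(a)+w(a,t)\big),\qquad t=1,\ldots,n,
\]
can be computed in deterministic $O(n)$ time.
\end{corollary}
\begin{proof}
Put $g(a)+w(a,t)$ in row $t$ and column $a+1$, and break ties in favor of the earlier column. The inequality on $w$ gives (M). Column $a+1$ can be evaluated as soon as the minimum of row $a$ is known. So Theorem~\ref{thm:time}(i) applies.
\end{proof}

The inequality holds whenever $w(a,t)$ is a concave function of $t-a$. Aligning sequences of lengths $m$ and $n$ with such a gap cost requires one online recurrence of this form for each row and each column of the alignment table~\cite{millermyers,galilgiancarlo}. Running these recurrences side by side takes $O(mn)$ time in total, the same bound as for affine gap costs.

\end{document}
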